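\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Upper bounds on the rate of quantum unique ergodicity\\ for almost every potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators on a compact manifold with a Gaussian random potential that does not depend on $\hbar$. We prove that, almost surely, all eigenfunctions near any Anosov energy level equidistribute. The rate is a power of $\hbar$ for ensembles of finite smoothness, and can be made arbitrarily close to a power for smooth ensembles. For these systems the logarithmic mean square bound of Zelditch and Schubert is thus replaced by a much smaller bound on every single eigenfunction. The same estimate holds for transition amplitudes. We then apply the result to Laplacians and obtain quantum unique ergodicity for almost every negatively curved metric in any conformal class.
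\end{abstract}

\section{Introduction}

When a Hamiltonian flow is ergodic, most eigenfunctions of its quantisation equidistribute in the semiclassical limit. This is the quantum ergodicity theorem \cite{Shn74,Zel87,Col85,HMR87}. It leaves open how fast the convergence is, and whether there are exceptional eigenfunctions.

Let $(M,g_0)$ be a smooth closed connected Riemannian manifold of dimension $d\geq2$ with Laplacian $\Delta_0$, and consider
\[
\cH=-\hbar^2\Delta_0+V .
\]
Write $\Sigma_E=\{|\xi|^2+V(x)=E\}$ for the energy shell, $\overline a_E$ for the Liouville mean of $a$ over $\Sigma_E$, and $I(E,\hbar)=[E-\alpha\hbar,E+\alpha\hbar]$. Let $\Psi^0(M)$ be the semiclassical pseudodifferential operators of order zero and $\sigma(A)$ the principal symbol, so that $A=\Op[\sigma(A)]+O(\hbar)$, see \cite{Zwo12}. Extending work of Zelditch \cite{Zel94}, Schubert \cite{Sch06} proved that if the flow on $\Sigma_E$ is ergodic with a rate $\gamma>0$, then the eigenfunctions $\psi_n$ satisfy
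\begin{equation}\label{eq:old}
\frac1{\#\{E_n\in I(E,\hbar)\}}\sum_{E_n\in I(E,\hbar)}
\big|\la\psi_n,A\psi_n\ra-\overline{\sigma(A)}_E\big|^2\leq C|\ln\hbar|^{-\min(\gamma,1)} .
\end{equation}
The logarithm is the Ehrenfest time. For Anosov flows without arithmetic structure it has remained the best known rate, see the survey \cite{Non26}. It is not only an artefact of the proof: for quantised cat maps the logarithmic bound is attained \cite{Sch08}, and exceptional eigenfunctions exist \cite{FND03}. We will show that for almost every potential neither of these things happens.

We first describe the potentials. Let $e_1,e_2,\dots$ be a real orthonormal eigenbasis of $-\Delta_0$, ordered by increasing eigenvalue. Fix any real $V_0\in C^\infty(M)$ and numbers $\delta_1\geq\delta_2\geq\dots>0$ with $\delta_j=O(j^{-s_0})$, where $s_0$ is a large constant depending only on $d$. With independent standard Gaussians $z_j$ we put
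\begin{equation}\label{eq:V}
V=V_0+\sum_{j\geq1}\delta_jz_je_j,\qquad m(\hbar):=\#\{j\,;\,\delta_j^2\geq\hbar\}.
\end{equation}
The potential is drawn once and is independent of $\hbar$. It is almost surely smooth if $\delta_j$ decreases faster than every power of $j$.

We call $E$ an \emph{Anosov energy} if $E>\max V$ and the Hamiltonian flow on $\Sigma_E$ is Anosov. This flow is a time change of the geodesic flow of the Jacobi metric $(E-V)g_0$, which is then Anosov as well. If $g_0$ has negative curvature, all large $E$ are Anosov energies. Our main result is the following.

\begin{thm}\label{thm:main}
Almost surely the potential \eqref{eq:V} has the following property. For every Anosov energy $E$ there is $c>0$ such that, for all $\alpha>0$ and $A\in\Psi^0(M)$, there is $C>0$ with
\begin{equation}\label{eq:main}
\big|\la\psi,A\psi\ra-\overline{\sigma(A)}_E\big|\leq C\,|\ln\hbar|\;m(\hbar)^{-c}
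\end{equation}
for all small $\hbar$ and every normalised eigenfunction $\psi$ of $\cH$ with eigenvalue in $I(E,\hbar)$. The exponent $c$ depends only on $d$ and on the minimal and maximal expansion rates of the geodesic flow of $(E-V)g_0$.
\end{thm}

\begin{cor}\label{cor:rates}
(i) If $\delta_j=j^{-s}$ with $s\geq s_0$, the right hand side of \eqref{eq:main} is $O(\hbar^{c/(3s)})$.

(ii) If $\delta_j=\exp(-(\ln j)^2)$, then $V$ is almost surely smooth and the right hand side of \eqref{eq:main} is $O(\exp(-\frac c2|\ln\hbar|^{1/2}))$.

(iii) For any positive function $\varepsilon(\hbar)\to0$ one can choose $(\delta_j)$ such that $V$ is almost surely smooth and the right hand side of \eqref{eq:main} is $O(\hbar^{\varepsilon(\hbar)})$.
\end{cor}

In each case the left hand side of \eqref{eq:old} decays faster than every power of $|\ln\hbar|^{-1}$, and there are no exceptional eigenfunctions. In Section \ref{sec:lap} we deduce the same for the Laplacian of the Jacobi metric. So the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS94} holds for almost every negatively curved metric in the sense of these ensembles, and in particular for a $C^\infty$-dense set of such metrics.

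Previously, quantum unique ergodicity in negative curvature was known for Hecke eigenfunctions on arithmetic quotients, beginning with \cite{Lin06}, and a polynomial variance was known in arithmetic situations such as \cite{LS04}. Without arithmetic, the semiclassical measures are known to have positive entropy \cite{Ana08,AN07} and, on surfaces, full support \cite{DJ18,DJN22}.

Random perturbations have been used in this context before. Eswarathasan and Rivi\`ere \cite{ER14} proved equidistribution of evolved states for typical perturbations, below the Ehrenfest time. Chatterjee and Galkowski \cite{CG18} obtained quantum unique ergodicity after adding a random nonlocal operator to a Dirichlet Laplacian. Closest in method is the work of Ingremeau and Vogel \cite{IV23,IV24}. They propagate Lagrangian states under an $\hbar$-dependent random perturbation and use the random phases that these acquire, obtaining improved $L^\infty$ bounds for a randomly conjugated Laplacian. Moy \cite{Moy26a,Moy26b} has studied the trace formula and spectral statistics for perturbations near Anosov energy levels.

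Theorem \ref{thm:main} falls short of what is expected in three respects. It gives no information on a prescribed potential or metric, for instance one of constant curvature, nor on the non-Anosov flows covered by \eqref{eq:old}. The exponent $c$ is small, whereas the predicted variance is of order $\hbar^{d-1}$ \cite{EFK95}. And for smooth potentials we do not reach a fixed power of $\hbar$, because only $\hbar^{-o(1)}$ of their modes are large enough for our argument.

The proof also controls transition amplitudes and quasimodes.

\begin{thm}\label{thm:off}
Almost surely, for every Anosov energy $E$, with $c$ as in Theorem \ref{thm:main}, and for all $\alpha>0$ and $A\in\Psi^0(M)$, there is $C>0$ such that the following holds for small $\hbar$. If $E'\in I(E,\hbar)$ and $\psi,\psi'$ are normalised with
\[
\|(\cH-E')\psi\|,\ \|(\cH-E')\psi'\|\leq\hbar\,m(\hbar)^{-3c},
\]
then
\[
\big|\la\psi',A\psi\ra-\overline{\sigma(A)}_E\la\psi',\psi\ra\big|\leq C\,|\ln\hbar|\;m(\hbar)^{-c}.
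\]
\end{thm}

As in \cite{Zel94,Sch06}, we average $A$ over a time $T$. But we take $T=m(\hbar)^{2c}$, and we bound the average in operator norm. To do this we add $\hbar\zeta A$ to the Hamiltonian, with $\zeta$ complex. The propagator is unitary for real $\zeta$, and its derivative at $\zeta=0$ is essentially the time integral of $A$. If the propagator is bounded by \emph{some} power of $\hbar^{-1}$ for $|\zeta|\leq T^{-1/2}$, the two constants theorem bounds this derivative by $C\sqrt T|\ln\hbar|$. Such a crude bound follows from a second moment estimate: the propagator is a sum over geodesics, and the random phases remove almost all off-diagonal terms.

Some of these ideas have precedents. Differentiating an interpolation inequality at the unitary point is the mechanism behind the entropic uncertainty principle \cite{MU88} used in \cite{AN07}. The sum over geodesics on the universal cover goes back to B\'erard \cite{Ber77}. The off-diagonal terms that survive come from close self-encounters of geodesics, as in the work of Sieber and Richter \cite{SR01}.

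The paper is organised as follows. Section \ref{sec:prel} contains the classical estimates and Section \ref{sec:long} the bound on time averages. Theorems \ref{thm:main} and \ref{thm:off} are proved in Section \ref{sec:proofs}, and Section \ref{sec:lap} treats Laplacians.

\section{Preliminaries}\label{sec:prel}

Let $g$ be a metric of class $C^k$ on $M$ whose geodesic flow $\Phi^t$ is Anosov. All expansions in this paper are taken to an order depending only on $d$. They therefore use a bounded number of derivatives, and we fix $k=k(d)$ large enough to supply them. We write $|f|_j$ for the $C^j$ norm and identify $SM$ with $S^*M$. Let $0<\kappa\leq\Gamma$ be such that $\|\ud\Phi^t\|\leq C\ue^{\Gamma|t|}$ and the stable and unstable bundles contract at rate $\kappa$ in forward and backward time respectively. Constants $C$, and the meaning of ``$T$ large'', may depend on $g$.

Let $\pi:X\to M$ be the universal cover. The metric has no conjugate points, and the vertical bundle is transversal to the stable one \cite{Kli74,Ebe73}. For $y\in X$ put $\rho=\operatorname{dist}(\cdot,y)$ and $Y=\nabla\rho$. We denote by $\gamma_\theta$ the unit speed geodesic leaving $y$ in the direction $\theta\in S_yX$, by $\gamma_x$ the one passing through $x$, and by $\bar\gamma=\pi\circ\gamma$ the projection. In polar coordinates $\ud x=J\,\ud\rho\,\ud\theta$, and $Y\ln J=\Delta\rho$. We set
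\[
\Omega_L=\{L+1\leq\rho\leq L+5\}.
\]
All estimates will be uniform in $y$.

By Green's estimate, $\nabla^2\rho$ is bounded on $\{\rho\geq1\}$, see \cite{Ebe73}. By transversality, the forward image of a vertical vector is comparable in size to that of its unstable component. Hence perpendicular Jacobi fields with $\cJ(0)=0$ satisfy
\begin{equation}\label{eq:jac}
|\cJ(s)|+|\cJ'(s)|\leq C\ue^{-\kappa(t-s)}|\cJ(t)|,\qquad 0\leq s\leq t,\quad t\geq1 .
\end{equation}

\begin{lem}\label{lem:geom}
The following hold on $\{\rho\geq1\}$, for $j\leq k/2$.

(i) $|\nabla^j\rho|\leq C$ for $j\geq1$.

(ii) The functions $\ln J$ and $x\mapsto\int_0^{\rho(x)}a(\dot{\bar\gamma}_x(s))\,\ud s$, where $|a|_1\leq1$, have bounded gradients.

(iii) Let $v\in[\frac12,2]$, $T\geq1$ and $(\pa_t+vY)f=F$ on $\{0\leq t\leq T,\ x\in\Omega_{vt}\}$. Then
\[
|f|_j\leq CT^{j+1}\big(|f(0,\cdot)|_j+|F|_j\big),
\]
where the norms involve only $x$-derivatives and the supremum is over this region.
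\end{lem}

\begin{proof}
Let $P_s$ be the flow of $-Y$. Its differential preserves $Y$ and, by \eqref{eq:jac}, contracts $Y^\perp$ by a factor $C\ue^{-\kappa s}$. For a covariant tensor $B$ the Lie derivative is $\cL_YB=\nabla_YB+\sum_iB(\dots,\nabla_{\cdot}Y,\dots)$, the sum running over the arguments, and
\begin{equation}\label{eq:lie}
B=P_s^*B+\int_0^sP_u^*(\cL_YB)\,\ud u .
\end{equation}
Let $j\geq3$. Differentiating $|\nabla\rho|^2=1$ $j$ times and commuting derivatives shows that $\cL_Y\nabla^j\rho$ is a polynomial in the $\nabla^i\rho$ with $1\leq i<j$, the curvature and its derivatives. By induction it is bounded. The component $\nabla^j\rho(Y,\dots,Y)$ vanishes. All other components have an argument in $Y^\perp$, so they are bounded by \eqref{eq:lie} with $s=\rho-1$. This proves (i).

For (ii), differentiate the integrals of $\Delta\rho$ and of $a$ along $\gamma_x$ with respect to $x$, and use (i) and \eqref{eq:jac}. For (iii), part (i) gives $(\pa_t+v\cL_Y)\nabla^jf=\nabla^jF+O(|f|_{j-1})$. Integrate along characteristics as in \eqref{eq:lie} and use induction on $j$.
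\end{proof}

The next lemma takes the place of the rate of ergodicity in \eqref{eq:old}.

\begin{lem}\label{lem:exp}
Let $a$ be a real function on $SM$ with Liouville mean zero and $|a|_1\leq1$. For $0\leq\lambda\leq1$ and $L\geq0$,
\[
\int_{S_yX}\exp\Big(\lambda\Big|\int_0^La(\dot{\bar\gamma}_\theta(s))\,\ud s\Big|\Big)\ud\theta\leq C(1+L)\ue^{C\lambda^2L}.
\]
\end{lem}

\begin{proof}
We first prove the bound for the integral over $SM$. The flow with its Liouville measure is a H\"older factor of a suspension over a mixing subshift of finite type $\mathsf s$ with a Gibbs measure \cite{BR75}. The integral $F$ of $a$ over a fibre of the suspension is H\"older and has mean zero. Sinai's lemma and the spectral gap of the transfer operator \cite{Bow75} give $F=F_1+F_2\circ\mathsf s-F_2$, where $F_1,F_2$ are bounded and the $F_1\circ\mathsf s^n$ are reverse martingale differences. By the Azuma--Hoeffding inequality the Birkhoff sums $F^{(n)}$ satisfy $\int\exp(\lambda|F^{(n)}|)\leq C\ue^{C\lambda^2n}$. The integral of $a$ over an orbit segment of length $L$ differs by $O(1)$ from some $F^{(n)}$ with $n\leq C(1+L)$. Summing over $n$ gives the bound on $SM$.

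To pass to one fibre, let $L\geq4$ and let $F(y,x)$ be the integral of $a$ along the geodesic from $y$ to $x$. The density $J=J(y,x)$ is symmetric. By Lemma \ref{lem:geom}(ii), $F$ and $\ln J$ have bounded gradients in both variables. So, for $\operatorname{dist}(y,y')\leq1$, the integral in the lemma is at most
\[
C\int_{|\operatorname{dist}(y,x)-L|\leq1}\frac{\ue^{\lambda|F(y,x)|}}{J(y,x)}\,\ud x
\leq C\int_{|\operatorname{dist}(y',x)-L|\leq2}\frac{\ue^{\lambda|F(y',x)|}}{J(y',x)}\,\ud x .
\]
This is at most $C$ times the corresponding integral over $S_{y'}X$. Now average over $y'$.
\end{proof}

We next count geodesics which stay close to a given one. For large $T$ put
\[
\epsilon=T^{-25},\qquad \ell=25\kappa^{-1}\ln T,\qquad n_0=\lceil1+4\Gamma/\kappa\rceil,
\]
so that $\ue^{-\kappa\ell}=\epsilon$. Let $\gamma$ be a geodesic from $y$ and $w(s)=\dot{\bar\gamma}(s)\in SM$. An integer $n\in[1,3T/\ell]$ is a \emph{return} of $\gamma$ if $w(n\ell)$ is within distance $\epsilon$ of $\pm w(s)$ for some $s\in[-4\ell,(n-1)\ell]$. Let $R(\theta)$ and $R(x)$ be the numbers of returns of $\gamma_\theta$ and $\gamma_x$.

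\begin{lem}\label{lem:returns}
For large $T$ we have $\int_{S_yX}T^{20R(\theta)}\,\ud\theta\leq CT^{20n_0}$.
\end{lem}

\begin{proof}
Let $d_n$ be the intrinsic distance on the sphere $\{\rho=n\ell\}$, regarded as a distance on $S_yX$, with balls $B_n(\theta,\cdot)$. By Lemma \ref{lem:geom} these spheres have bounded second fundamental form, and $J$ changes by a bounded factor over bounded distances. So a $d_n$-ball about $\theta$ with radius in $[\frac12,3]$ has measure comparable to $1/J(\gamma_\theta(n\ell))$. Also, for $\varrho\leq1$, the set of $\theta$ with $\operatorname{dist}(\gamma_\theta(n\ell),x)\leq\varrho$ has measure at most $C\varrho^{d-1}/J(x)$.

By \eqref{eq:jac}, $d_n\leq C_1\epsilon\,d_{n'}$ whenever $n<n'$. Let $G_n$ be the set of $\theta$ for which $n$ is a return, and let $G_n^+$ be its closed $C_1\epsilon$-neighbourhood for $d_n$. We claim that for $n\geq n_0$
\begin{equation}\label{eq:porous}
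|G_n^+\cap B_n(\theta_0,2)|\leq CT^{-24}|B_n(\theta_0,1)| .
\end{equation}
Let $\theta\in G_n\cap B_n(\theta_0,3)$. By \eqref{eq:jac} and the choice of $n_0$, the velocities of $\gamma_\theta$ and $\gamma_{\theta_0}$ are $C\epsilon$-close on $[-4\ell,(n-1)\ell]$. Cut this part of $\bar\gamma_{\theta_0}$ into $O(T)$ segments of small fixed length. Only $O(T)$ lifts of these segments come within distance $4$ of $\gamma_{\theta_0}(n\ell)$. The vector $\dot\gamma_\theta(n\ell)$ is $C\epsilon$-close to $\pm\dot\gamma_*(s)$ for one of these lifts $\gamma_*$ and some $s$.

Since $\nabla^2\rho$ is bounded and $\gamma_*$ is short, it follows that $|(\rho\circ\gamma_*)'|\geq\frac12$ along all of $\gamma_*$. The condition $|\rho(\gamma_*(s))-n\ell|\leq C\epsilon$ then confines $s$ to an interval of length $O(\epsilon)$. Hence the points $\gamma_\theta(n\ell)$ with $\theta\in G_n^+\cap B_n(\theta_0,2)$ lie in $O(T)$ balls of radius $O(\epsilon)$. This gives \eqref{eq:porous}.

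Now let $n_0\leq n_1<\dots<n_j$ and $G=G_{n_1}\cap\dots\cap G_{n_j}$. We show by induction on $j$ that $|G\cap B|\leq T^{-23j}|B|$ for every ball $B=B_{n_1}(\theta_0,1)$. The case $j=1$ follows from \eqref{eq:porous}. For $j>1$, cover $G\cap B$ by the $d_{n_2}$-balls $B'$ of radius $1$ centred at a maximal $1$-separated subset of $G\cap B$. They lie in $G_{n_1}^+\cap B_{n_1}(\theta_0,2)$, and the concentric balls of radius $\frac12$ are disjoint. So $\sum|B'|\leq CT^{-24}|B|$, and the induction hypothesis applied to each $B'$ proves the assertion.

Covering all of $S_yX$ in the same way gives $|G|\leq CT^{-23j}$. Finally
\[
T^{20R}\leq T^{20n_0}\prod_{n_0\leq n\leq3T/\ell}(1+T^{20}1_{G_n}).
\]
Expanding the product bounds its integral by $C(1+T^{-3})^{3T}\leq C$.
\end{proof}

For $x\in\Omega_L$ let $I_x=[\rho(x)-L,\rho(x)]$. Given $r>0$, we say that $x'\in\Omega_L$ \emph{shadows} $x$ if $\pi x'=\pi x$ and $\bar\gamma_{x'}(I_{x'})$ lies in the $r$-neighbourhood of $\bar\gamma_x(I_x)$.

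\begin{lem}\label{lem:count}
There is $b>0$, depending only on $\Gamma/\kappa$, such that the following holds for $r=T^{-b}$, large $T$ and $1\leq L\leq2T$. For $x\in\Omega_L$ and $R'\geq0$, at most $T^{6R(x)+3R'+3}$ points $x'$ with $R(x')=R'$ shadow $x$.
\end{lem}

\begin{proof}
We write $\approx$ if two unit vectors are at distance at most $rT^p$, where $p$ depends only on $\Gamma/\kappa$ and may increase a bounded number of times. This relation is preserved by flowing for a time at most $4\ell$, and by chains of at most $T$ steps. We choose $b$ so large that all the relations below hold with distance at most $\epsilon$. Let $w,w'$ be the velocities of $\bar\gamma_x,\bar\gamma_{x'}$, where $x'$ shadows $x$ and $R(x')=R'$.

A unit segment of $\gamma_{x'}(I_{x'})$ is covered by the $r$-neighbourhoods of $O(T)$ lifts of segments of $\bar\gamma_x(I_x)$ of length at most $1$. One of these neighbourhoods contains two of its points at distance at least $1/(CT)$ from each other. There the two directions agree up to sign and an error $O(Tr)$. Flowing for a time at most $6$, we find for each integer $0\leq n\leq(L+5)/\ell$ a sign $\varsigma_n$ and a time $s_n\in[-5,L+11]$ with
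\[
w'(n\ell)\approx\varsigma_nw(s_n).
\]
For $n\geq1$ put $\hat s_n=s_{n-1}+\varsigma_{n-1}\ell$, so that also $w'(n\ell)\approx\varsigma_{n-1}w(\hat s_n)$. Fix $\iota\in(0,\frac14)$ less than a quarter of the injectivity radius. Call $n$ a \emph{switch} if $|s_n-\hat s_n|>\iota$. If $n$ is not a switch, then $\bar\gamma_x$ is minimising between $s_n$ and $\hat s_n$, and therefore
\begin{equation}\label{eq:noswitch}
|s_n-\hat s_n|\leq\epsilon,\qquad\varsigma_n=\varsigma_{n-1}.
\end{equation}

Let $n$ be a switch, and let $\tau_n'<\tau_n$ be the numbers $s_n,\hat s_n$ in increasing order. Define the integer $j=j(n)$ by $u:=j\ell-\tau_n\in[\ell,2\ell)$. Then $1\leq j\leq3T/\ell$, and we claim that $j$ is a return of $\gamma_x$. There are two cases.

If $w(\tau_n)\approx-w(\tau'_n)$, then $w(j\ell)\approx-w(\tau_n'-u)$, and $\tau_n'-u\in[-4\ell,(j-1)\ell]$. If $w(\tau_n)\approx w(\tau_n')$, put $q=\tau_n-\tau_n'>\iota$. Then $w(t)\approx w(t-q)$ for $t\in[\tau_n,\tau_n+2\ell]$. Subtracting $q$ from $j\ell$ at most $1+2\ell/\iota$ times, we reach a time $s\in(\tau_n',\tau_n]\subset[-4\ell,(j-1)\ell]$ with $w(j\ell)\approx w(s)$. This proves the claim.

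Suppose that $n$ and $n'\geq n+2$ are switches with $j(n)=j(n')$. Then $|\tau_n-\tau_{n'}|<\ell$ and, for suitable signs,
\[
w'(n'\ell)\approx\pm w(\tau_{n'})\approx\pm w'\big(n\ell\pm(\tau_{n'}-\tau_n)\big).
\]
So $n'$ is a return of $\gamma_{x'}$. Thus, among the switches with a given $j$, all but the first two are returns of $\gamma_{x'}$. The number of switches is therefore at most $2R(x)+R'$.

Record the triple $(n,\varsigma_n,\lfloor s_n/\iota\rfloor)$ for $n=0$ and for every switch. There are at most $(CT^2)^{2R(x)+R'+1}$ possible records. If $x'$ and $x''$ have the same record, then by \eqref{eq:noswitch} their signs agree and their times $s_n$ differ by at most $2\iota$ for all $n$. So $\bar\gamma_{x'}$ and $\bar\gamma_{x''}$ stay within distance $3\iota$ of each other on $[0,L+5]$. Their lifts both start at $y$, so by continuity these too stay within $3\iota$. Hence $\operatorname{dist}(x',x'')\leq5$. As $\pi x'=\pi x''$, each record belongs to a bounded number of points.
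\end{proof}

\section{Time averages beyond the Ehrenfest time}\label{sec:long}

Now let $g=\nu g_0$, with $\nu>0$ of class $C^k$, have Anosov geodesic flow. Norms and inner products in this section are those of $L^2(M,g)$. With $b$ from Lemma \ref{lem:count} we define
\begin{equation}\label{eq:c}
\frac1{2c}=\max\{2+(2d+1)b,\ 4+10n_0\}.
\end{equation}
Let $N=d+16$, and let $\beta=\beta(d)\in(0,\frac1{20}]$ be a constant to be fixed in Proposition \ref{prop:wkb}. For small $h$ we consider parameters
\begin{equation}\label{eq:par}
\Lambda=h^{-\beta},\qquad1\leq m\leq\Lambda,\qquad1\leq T\leq m^{2c},\qquad\omega^*\in\R^m,\quad|\omega^*|\leq2\Lambda .
\end{equation}
Constants, and the meaning of ``$h$ small'', do not depend on $m$, $T$ or $\omega^*$. For a standard Gaussian vector $\omega\in\R^m$ put
\begin{equation}\label{eq:H}
Z_\omega=\Lambda\sum_{j\leq m}\omega_je_j,\qquad W=\frac{Z_{\omega-\omega^*}}{2\nu},\qquad H=-\frac h2\Delta_g+W .
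\end{equation}
Let $\Pi_m$ be the orthogonal projection in $L^2(M,g_0)$ onto the span of $e_1,\dots,e_m$. The local Weyl law and Sobolev's inequality give
\begin{equation}\label{eq:ej}
\sum_{j\leq m}e_j(x)^2\leq Cm,\qquad|e_j|_i\leq C_ij^{1+i/d},\qquad|f-\Pi_mf|_0\leq Cm^{-1}|f|_{2d}.
\end{equation}

Let $a$ be a real function on $S^*M$ with mean zero and $|a|_{k_1}\leq1$, where $k_1=k_1(d)$ is large. Extend it to $\tilde a(x,\xi)$, homogeneous of degree zero for $\frac12\leq|\xi|\leq2$ and cut off smoothly near $0$ and $\infty$. Let $\check a(x,z)=(2\pi)^{-d}\int\ue^{-\ui z\cdot\xi}\tilde a(x,\xi)\,\ud\xi$. We quantise $a$ by the Hermitian kernel
\[
A(x,x')=h^{-d}\chi_0(|z|^2/h)\,\check a(\bar x,z/h),\qquad x=\exp_{\bar x}(-z/2),\quad x'=\exp_{\bar x}(z/2),
\]
where $\chi_0\in C_c^\infty(-1,1)$ is real and equals $1$ near $0$. In local coordinates
\[
Au(x)=\int K_h(x,z)u(x+hz)\,\ud z .
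\]
Here $K_h=0$ for $|z|>Ch^{-1/2}$, and the limit $K_0$ satisfies $\int K_0\ue^{\ui z\cdot\xi}\ud z=\tilde a(x,\xi)$. For $|\alpha|\leq2N$,
\begin{equation}\label{eq:K}
\int\la z\ra^{2N+2}\big(|\pa_x^\alpha K_0|+h^{-1}|\pa_x^\alpha(K_h-K_0)|\big)\ud z\leq C .
\end{equation}
The operators $A$ and $H$ lift to $X$. The lifts are intertwined with them by $\pi_*u(x)=\sum_{\pi x'=x}u(x')$.

Let $v\in[\frac12,2]$, $0\leq t\leq T$, $L=vt$, and let $\zeta$ be complex with $|\zeta|\leq2T^{-1/2}$. On $\Omega_L$ define
\[
S(t,x)=\frac1v\int_{I_x}\big(W(\bar\gamma_x(s))+\zeta a(\dot{\bar\gamma}_x(s))\big)\ud s .
\]
Then $(\pa_t+vY)S=W+\zeta a(Y)$ and $S(0,\cdot)=0$. The following proposition says that on average the different sheets of $X$ hardly interfere.

\begin{prop}\label{prop:ms}
Let $f(x,\omega)$ be supported in $x\in\Omega_L$ and entire in $\omega\in\mathbb C^m$. Suppose that $|f|\leq(\Lambda+|\omega|)^p$ for $|\operatorname{Im}\omega|\leq\Lambda^3$. Then for large $T$ and small $h$
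\[
\E\big\|\pi_*(J^{-1/2}\ue^{-\ui S}f)\big\|^2\leq C_p\Lambda^{6p+1}.
\]
\end{prop}

\begin{proof}
We may assume $L\geq1$, since otherwise only boundedly many sheets contribute. Write $\int_{I_x}W(\bar\gamma_x)\,\ud s=\Xi_x\cdot(\omega-\omega^*)$ with $\Xi_x\in\R^m$. By \eqref{eq:ej}, $|\Xi_x|\leq C\Lambda^{5/2}$. A shift of contour gives
\[
\E\big[\ue^{-\ui\Xi\cdot\omega}F(\omega)\big]=\ue^{-|\Xi|^2/2}\,\E\,F(\omega-\ui\Xi).
\]
We apply this with $\Xi=(\Xi_x-\Xi_{x'})/v$ and $F(\omega)=f(x,\omega)\overline{f(x',\bar\omega)}$. The expectation in the proposition is then at most
\begin{equation}\label{eq:pairs}
C_p\Lambda^{6p}\int_{\Omega_L}\sum_{x'\in\Omega_L,\ \pi x'=\pi x}G(x)G(x')\,\ue^{-|\Xi_x-\Xi_{x'}|^2/8}\,\ud x,
\end{equation}
where $G(x)=J(x)^{-1/2}\exp\big(4T^{-1/2}|\int_{I_x}a(\dot{\bar\gamma}_x)\,\ud s|\big)$. The sum has at most $C\ue^{CT}$ terms. By symmetry and $2G(x)G(x')\leq G(x)^2+G(x')^2$, the pairs with $|\Xi_x-\Xi_{x'}|>T$ contribute at most $C\ue^{CT-T^2/8}\int G^2\leq C\int G^2$ to the integral.

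We claim that if $|\Xi_x-\Xi_{x'}|\leq T$, then $x'$ shadows $x$ with $r=T^{-b}$. If not, some point of $\bar\gamma_{x'}(I_{x'})$ has distance at least $r$ from $\bar\gamma_x(I_x)$. Choose a bump function $0\leq\chi\leq1$ supported in the $r$-ball about this point, equal to $1$ on a ball of radius $r/C$, with $|\chi|_{2d}\leq Cr^{-2d}$. The integrals of $\chi/2\nu$ along the two segments differ by at least $r/C$. Splitting $\chi=\Pi_m\chi+(\chi-\Pi_m\chi)$ and using \eqref{eq:ej}, we obtain
\[
r/C\leq C\Lambda^{-1}|\Xi_x-\Xi_{x'}|+CTm^{-1}r^{-2d}\leq CTm^{-1}r^{-2d}.
\]
But $m\geq T^2r^{-2d-1}$ by \eqref{eq:c} and \eqref{eq:par}, so this is impossible for large $T$.

For these remaining pairs we use
\[
2G(x)G(x')\leq G(x)^2T^{4R(x)-4R(x')}+G(x')^2T^{4R(x')-4R(x)}.
\]
The two terms contribute equally, by symmetry. By Lemma \ref{lem:count}, the sum over $x'$ of $T^{4R(x)-4R(x')}$ is at most
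\[
\sum_{R'\geq0}T^{6R(x)+3R'+3}\,T^{4R(x)-4R'}\leq2T^{10R(x)+3}.
\]
In polar coordinates the factor $J^{-1}$ in $G^2$ cancels. So the integral in \eqref{eq:pairs} is at most
\[
CT^3\int_{S_yX}\exp\Big(8T^{-1/2}\Big|\int_0^La(\dot{\bar\gamma}_\theta)\,\ud s\Big|\Big)T^{10R(\theta)}\,\ud\theta .
\]
By the Cauchy--Schwarz inequality and Lemmas \ref{lem:exp} and \ref{lem:returns}, this is at most $CT^{4+10n_0}\leq C\Lambda$.
\end{proof}

We now construct approximate solutions for the Hamiltonian $H+\zeta A$. Their errors have the same form as the solutions themselves, so Proposition \ref{prop:ms} controls both.

\begin{prop}\label{prop:wkb}
Let $\phi=\pi_*(\ue^{\ui v\rho/h}f_{\rm in})$, where $f_{\rm in}$ is deterministic, supported in $\{2\leq\rho\leq4\}$ and bounded in $C^{2N}$. For large $T$ and small $h$ there is a random function $u(t,\zeta)$ on $M$, holomorphic in $\zeta$, such that $u(0,\zeta)=\phi$ and
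\[
\E\|u(t,\zeta)\|\leq Ch^{-1},\qquad\E\|(\ui\pa_t-H-\zeta A)u(t,\zeta)\|\leq Ch^{N-1}
\]
for $0\leq t\leq T$ and $|\zeta|\leq2T^{-1/2}$.
\end{prop}

\begin{proof}
Put $\Theta=\frac12\ln J+\ui S$ and $e=\exp(\ui(v\rho-v^2t/2)/h-\Theta)$. A direct computation on $X$ gives
\[
(\ui\pa_t-H-\zeta A)(ef)=e\,\big(\ui(\pa_t+vY)f+h\cR f\big),
\]
where
\[
\cR f=\tfrac12\ue^{\Theta}\Delta(\ue^{-\Theta}f)-\zeta h^{-1}\big(e^{-1}A(ef)-a(Y)f\big).
\]
Define $f_0,\dots,f_{N-1}$ by
\[
(\pa_t+vY)f_0=0,\quad f_0(0)=J^{1/2}f_{\rm in};\qquad(\pa_t+vY)f_j=\ui\cR f_{j-1},\quad f_j(0)=0 .
\]
The operator $\cR$ enlarges supports by at most $h^{1/2}$, so all these functions and $\cR f_{N-1}$ are supported in $\frac32\leq\rho-vt\leq\frac92$. They are entire in $(\zeta,\omega)$. With $u=\pi_*(e\sum_{j<N}h^jf_j)$ we have
\[
(\ui\pa_t-H-\zeta A)u=h^N\pi_*(e\,\cR f_{N-1}).
\]

It remains to bound the amplitudes for $|\operatorname{Im}\omega|\leq\Lambda^3$. We have $(\pa_t+vY)\Theta=\frac v2\Delta\rho+\ui W+\ui\zeta a(Y)$. Lemma \ref{lem:geom} and \eqref{eq:ej} give
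\begin{equation}\label{eq:theta}
|\Theta|_{2N+2}\leq(\Lambda+|\omega|)^{p_1},\qquad|\operatorname{Re}\Theta|_1\leq C\Lambda^8\leq h^{-1/2},
\end{equation}
with $p_1$ depending only on $d$. In local coordinates $e^{-1}A(ef)(x)=\int K_h(x,z)Q(x,z,h)\,\ud z$, where
\[
Q(x,z,\tau)=\exp\Big(\ui v\frac{\rho(x+\tau z)-\rho(x)}\tau+\Theta(x)-\Theta(x+\tau z)\Big)f(x+\tau z),
\]
and $\int K_0(x,z)Q(x,z,0)\,\ud z=a(Y)f$. For $0\leq\tau\leq h$ and $|z|\leq Ch^{-1/2}$ the exponential is bounded, by \eqref{eq:theta}. Hence for $|\alpha|\leq j$
\[
|\pa_x^\alpha\pa_\tau Q|\leq C\la z\ra^{j+2}(1+|\Theta|_{j+1})^{j+1}|f|_{j+1}.
\]
Together with \eqref{eq:K} this shows that
\[
|\cR f|_j\leq C(1+|\Theta|_{j+2})^{j+2}|f|_{j+2},\qquad j\leq2N-2 .
\]
By Lemma \ref{lem:geom}(iii) and induction, $\sum_j|f_j|_{2N-2j}+|\cR f_{N-1}|_0\leq(\Lambda+|\omega|)^p$ for some $p$ depending only on $d$. We now fix $\beta\leq\frac1{20}$ with $(6p+1)\beta\leq2$ and apply Proposition \ref{prop:ms}. The deterministic phase $\ue^{\ui(v\rho-v^2t/2)/h}$ is included in the amplitude.
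\end{proof}

To reach general initial data we use a resolution of the identity by spherical waves. Let $\sum_i\chi_i^2=1$ be a finite partition of unity, with $\chi_i$ supported in a small ball, and lift this ball to a ball about $x_i\in X$. For $\eta\in T^*_{x_i}X\setminus0$ put
\[
\varphi(x,\eta)=|\eta|\operatorname{dist}\big(x,\exp_{x_i}(-3\eta/|\eta|)\big),\qquad
\phi_{i,\eta}=\chi_i\,|\det\pa_x\pa_\eta\varphi|^{1/2}\ue^{\ui\varphi/h},
\]
where the determinant refers to the Riemannian volumes. For $\frac12\leq|\eta|\leq2$ the $\phi_{i,\eta}$ are initial data as in Proposition \ref{prop:wkb}, with $v=|\eta|$. Choose $\chi\in C_c^\infty(\frac12,2)$ with $\chi(1)=1$ and set
\begin{equation}\label{eq:res}
\cK=(2\pi h)^{-d}\sum_i\int\chi(|\eta|)\,\phi_{i,\eta}\la\phi_{i,\eta},\cdot\,\ra\,\ud\eta .
\end{equation}
We have $\pa_x\varphi(x_i,\eta)=\eta$ and $|\pa_x\varphi|=|\eta|$. Write $\varphi(x,\eta)-\varphi(x',\eta)=(x-x')\cdot\xi(x,x',\eta)$. On a small ball $\eta\mapsto\xi$ is a diffeomorphism, and changing variables shows that $\cK=\Op[\chi(|\xi|_g)]+O(h)$ in operator norm. In particular $\cK$ is bounded, and
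\begin{equation}\label{eq:Ku}
\|\cK u-u\|\leq C\|(h^2\Delta_g+1)u\|+Ch\|u\| .
\end{equation}

\begin{lem}\label{lem:two}
Let $F$ be an operator valued function, holomorphic near $\{|\zeta|\leq\varrho\}$. Suppose that $\|F\|\leq1$ on the real diameter and $\|F\|\leq\ue^K$ on the disc, where $K\geq1$. Then $\|F'(0)\|\leq CK/\varrho$.
\end{lem}

\begin{proof}
In either half disc, the harmonic measure of the circular arc seen from $\zeta$ is at most $C|\zeta|/\varrho$. Since $\ln\|F\|$ is subharmonic, $\|F(\zeta)\|\leq\exp(CK|\zeta|/\varrho)$. Apply Cauchy's estimate on the circle $|\zeta|=\varrho/K$.
\end{proof}

\begin{prop}\label{prop:avg}
Assume \eqref{eq:par} and let $h$ be small. For each $a$ as above, with probability at least $1-h^{12}$,
\[
\Big\|\frac1T\int_0^T\ue^{\ui tH}A\,\ue^{-\ui tH}\cK\,\ud t\Big\|\leq C\frac{|\ln h|}{\sqrt T}.
\]
The constant, and the meaning of ``$h$ small'', are independent of $a$.
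\end{prop}

\begin{proof}
For bounded $T$ there is nothing to prove, so let $T$ be large. Define $\cU(t,\zeta)$ by replacing the first factor $\phi_{i,\eta}$ in \eqref{eq:res} by the corresponding function $u(t,\zeta)$ of Proposition \ref{prop:wkb}. Put $\cE=(\ui\pa_t-H-\zeta A)\cU$. Then $\cU(0,\zeta)=\cK$, $\E\|\cU\|\leq Ch^{-d-1}$ and $\E\|\cE\|\leq Ch^{N-d-1}$.

Cauchy's formula on the circle $|\zeta|=2T^{-1/2}$ gives the same bounds for the suprema over the disc $|\zeta|\leq T^{-1/2}$. By Markov's inequality, with probability at least $1-h^{12}$ we have on this disc
\[
\sup_\zeta\|\cU(T,\zeta)\|\leq h^{-d-14},\qquad\int_0^T\sup_\zeta\|\cE(t,\zeta)\|\,\ud t\leq h^{N-d-14}=h^2 .
\]
For real $\zeta$ the operator $H+\zeta A$ is selfadjoint, so Duhamel's formula gives
\[
\cU(t,\zeta)=\ue^{-\ui t(H+\zeta A)}\cK+O(h^2).
\]
In particular $\|\cU(T,\zeta)\|\leq C$ on the real diameter, and Lemma \ref{lem:two} yields $\|\pa_\zeta\cU(T,0)\|\leq C\sqrt T|\ln h|$. On the other hand,
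\[
\ue^{\ui TH}\cU(T,\zeta)=\cK-\ui\int_0^T\ue^{\ui tH}\big(\zeta A\,\cU(t,\zeta)+\cE(t,\zeta)\big)\ud t .
\]
Differentiating at $\zeta=0$ and using Cauchy's estimate for $\cE$, we get
\[
\ue^{\ui TH}\pa_\zeta\cU(T,0)=-\ui\int_0^T\ue^{\ui tH}A\,\ue^{-\ui tH}\cK\,\ud t+O(h^2T).\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:off}}\label{sec:proofs}

We first translate Proposition \ref{prop:avg} into a statement on quasimodes. For a positive continuous function $\nu$, let $\overline a_\nu$ be the Liouville mean of $a$ over $\{|\xi|_{g_0}^2=\nu(x)\}$. Define
\[
D(\nu;h,T)=\sup\big|\la\psi',(\Op[a]-\overline a_\nu)\psi\ra\big| ,
\]
where $\Op$ is a fixed quantisation with parameter $h$. The supremum is over all $a\in C_c^\infty(T^*M)$ with $|a|_{k_2}\leq1$ in a fixed atlas, and over all $\psi,\psi'$ normalised in $L^2(M,g_0)$ with
\begin{equation}\label{eq:qm}
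\|(h^2\Delta_0+\nu)\psi\|,\ \|(h^2\Delta_0+\nu)\psi'\|<2hT^{-3/2}.
\end{equation}
Here $k_2=k_2(d)$ is large compared with $k_1$, and $k$ is large compared with $k_2$. We put $D=0$ if $\nu$ is not positive or if there are no such $\psi$. The function $D$ is lower semicontinuous in $\nu\in C^0(M)$, hence measurable.

\begin{prop}\label{prop:D}
Let $\nu\in C^k$ be positive and let $\nu g_0$ have Anosov geodesic flow. There are $C_\nu,h_\nu>0$ such that for $h\leq h_\nu$ and all parameters satisfying \eqref{eq:par}
\[
\mathbb P\Big(D(\nu-hZ_{\omega-\omega^*};h,T)>C_\nu|\ln h|\,T^{-1/2}\Big)\leq h^{10}.
\]
\end{prop}

\begin{proof}
Let $g=\nu g_0$. Identify $S^*_gM$ with the smooth $g_0$-unit bundle by radial scaling, and expand in eigenfunctions of a Laplacian on that manifold. After normalising and subtracting means, we obtain real functions $a_1,a_2,\dots$ on $S^*_gM$ with mean zero and $|a_i|_{k_1}\leq1$. Every $f$ with mean zero can be written as $f=\sum c_ia_i$ with $|c_i|\leq Ci^{-2}|f|_{k_2}$. Let $A_i$ be the quantisation of $a_i$ from Section \ref{sec:long}. Outside an event of probability at most $h^{10}$, we have $|\omega|\leq\Lambda$ and the bound of Proposition \ref{prop:avg} holds for all $i\leq1/h$. Fix such an $\omega$ and put $\tilde\nu=\nu-hZ_{\omega-\omega^*}$. By \eqref{eq:ej}, $|\tilde\nu-\nu|_0\leq Ch^{1/2}$.

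Let $\psi,\psi'$ satisfy \eqref{eq:qm} with $\tilde\nu$ in place of $\nu$. Put $u=\nu^{-(d-2)/4}\psi$, and define $u'$ likewise. We have
\begin{equation}\label{eq:conf}
\Delta_gu=\nu^{-(d+2)/4}(\Delta_0-q_\nu)\psi,\qquad q_\nu=\nu^{-(d-2)/4}\Delta_0\big(\nu^{(d-2)/4}\big).
\end{equation}
With $H$ as in \eqref{eq:H} it follows that
\[
\Big\|\Big(H-\frac1{2h}\Big)u\Big\|\leq CT^{-3/2},\qquad\|(h^2\Delta_g+1)u\|\leq Ch^{1/2},
\]
and the same holds for $u'$. So for $0\leq t\leq T$ the operator $\ue^{-\ui tH}$ multiplies both $u$ and $u'$ by $\ue^{-\ui t/2h}$, up to an error $O(T^{-1/2})$. Also $\cK u=u+O(h^{1/2})$ by \eqref{eq:Ku}. Proposition \ref{prop:avg} therefore gives
\[
|\la u',A_iu\ra_g|\leq C|\ln h|\,T^{-1/2},\qquad i\leq1/h .
\]

Given $a$ with $|a|_{k_2}\leq1$, let $f$ be the restriction of $(a-\overline a_\nu)/\nu$ to $S_g^*M$. Since $|\xi|_{g_0}^2-\nu=\nu(|\xi|_g^2-1)$, the function $f$ has mean zero for the Liouville measure of $g$. Two operators whose principal symbols agree on $S^*_gM$ agree on $u$ up to $O(h^{1/2})$. Hence, with $f=\sum c_ia_i$,
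\begin{equation}\label{eq:transfer}
\la\psi',(\Op[a]-\overline a_\nu)\psi\ra_{g_0}=\sum_ic_i\la u',A_iu\ra_g+O(h^{1/2}).
\end{equation}
The terms with $i>1/h$ contribute $O(h)$, and $\overline a_{\tilde\nu}=\overline a_\nu+O(h^{1/2})$. This proves the proposition.
\end{proof}

The constants $C_\nu$ and $h_\nu$ need not be uniform in $\nu$. The freedom in $\omega^*$ will allow us to take for $\nu$ the sample $E-V$ itself.

\begin{proof}[Proof of Theorem \ref{thm:off}]
Choose $s_0\geq1/\beta$ so large that $V\in C^k$ almost surely. For large integers $q$ put $h=q^{-1/2}$, $\Lambda=h^{-\beta}$ and $m=m(h)$. Then $m\leq Ch^{-1/(2s_0)}\leq\Lambda$, and $t_j:=h\Lambda/\delta_j\leq1$ for $j\leq m$. Enlarge the probability space by independent standard Gaussians $z_j'$ and set
\[
\omega^{(q)}_j=t_jz_j+(1-t_j^2)^{1/2}z_j'\quad(j\leq m),\qquad V_q=V-hZ_{\omega^{(q)}} .
\]
Then $\omega^{(q)}$ is a standard Gaussian vector. It is uncorrelated with $V_q$, and hence independent of it.

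For $E''\in q^{-1}\mathbb Z$ with $|E''|\leq q$ and for integers $1\leq T\leq q$, define the conditional quantile
\[
\widehat D_q(E'',T)=\min\big\{\lambda\geq0\,;\,\mathbb P_\omega\big(D(E''-V_q-hZ_\omega;h,T)>\lambda\big)\leq h^{10}\big\}.
\]
In this probability $V_q$ is held fixed and $\omega$ is a standard Gaussian vector. By independence, $D(E''-V;h,T)>\widehat D_q(E'',T)$ has probability at most $h^{10}=q^{-5}$. There are $O(q^3)$ pairs $(E'',T)$, and the probabilities of $|\omega^{(q)}|>\Lambda$ are summable in $q$. By the Borel--Cantelli lemma, almost surely, for all large $q$ and all pairs $(E'',T)$,
\begin{equation}\label{eq:BC}
D(E''-V;h,T)\leq\widehat D_q(E'',T),\qquad|\omega^{(q)}|\leq\Lambda .
\end{equation}

Fix a sample for which \eqref{eq:BC} holds and $V\in C^k$. The rest of the argument is deterministic. Let $E$ be an Anosov energy, put $\nu=E-V$, and let $c$ be given by \eqref{eq:c} for the metric $\nu g_0$. Given a small $\hbar$ and $E'\in I(E,\hbar)$, take $q=\lceil\hbar^{-2}\rceil$ and $T=\lfloor m(\hbar)^{2c}\rfloor$, and let $E''$ be a point of $q^{-1}\mathbb Z$ nearest to $E'$. Then $h\leq\hbar$, $h/\hbar=1+O(\hbar^2)$ and $T\leq m(h)^{2c}$. Since $e_1$ is constant and $E''-E=O(h)$, we can write
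\[
E''-V_q-hZ_\omega=\nu-hZ_{\omega-\omega^*},\qquad\omega^*=\omega^{(q)}+O(\Lambda^{-1}).
\]
In particular $|\omega^*|\leq2\Lambda$. Proposition \ref{prop:D} bounds the quantile $\widehat D_q(E'',T)$, and with \eqref{eq:BC} we obtain
\[
D(E''-V;h,T)\leq C_\nu|\ln h|\,T^{-1/2}\leq C|\ln\hbar|\,m(\hbar)^{-c}.
\]

If $\psi$ is as in the theorem, then
\[
\|(h^2\Delta_0+E''-V)\psi\|\leq\hbar\,m(\hbar)^{-3c}+O(\hbar^2)<2hT^{-3/2},
\]
and the same holds for $\psi'$. Let $a\in C_c^\infty(T^*M)$ agree with $\sigma(A)$ near $\Sigma_E$. Since $\|(\cH-E)\psi\|=O(\hbar)$, we have $A\psi=\Op[a]\psi+O(\hbar)$, whether $\Op$ is taken with parameter $\hbar$ or $h$. Finally $\overline a_{E''-V}=\overline{\sigma(A)}_E+O(\hbar)$. This proves the estimate. The conclusion concerns only $V$, so by Fubini's theorem it holds almost surely on the original probability space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:rates}]
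Theorem \ref{thm:main} is the case of Theorem \ref{thm:off} in which $\psi=\psi'$ is an eigenfunction with eigenvalue $E'$.

In cases (i) and (ii) of the corollary, $m(\hbar)$ is the integer part of $\hbar^{-1/(2s)}$ and of $\exp((\frac12|\ln\hbar|)^{1/2})$ respectively. For (iii) take $\delta_j=j^{-s_j}$, with $s_j\geq s_0$ increasing to infinity, and put $s(\hbar)=s_{\lfloor1/\hbar\rfloor}$. Then $m(\hbar)\geq\lfloor\hbar^{-1/(2s(\hbar))}\rfloor$. It suffices to let $s_j$ grow so slowly that $s(\hbar)(\varepsilon(\hbar)+|\ln\hbar|^{-1/2})\to0$.
\end{proof}

\section{Laplacians}\label{sec:lap}

Because Theorem \ref{thm:off} allows quasimodes, it applies to the Laplacian of the random metric
\[
g=\Big(1-V_0-\sum_{j\geq1}\delta_jz_je_j\Big)g_0=(1-V)g_0 .
\]
As $V_0$ is arbitrary, this ensemble can be centred at any smooth metric in the conformal class of $g_0$. We write $\mu_g$ for the normalised Liouville measure on $S^*_gM$.

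\begin{thm}\label{thm:lap}
Almost surely on the event that $1-V>0$ and $g$ has Anosov geodesic flow, there is $c>0$ with the following property. For every classical pseudodifferential operator $B$ of order zero there is $C>0$ such that every normalised solution of $-\Delta_gu=\lambda^2u$ with $\lambda$ large satisfies
\[
\Big|\la u,Bu\ra_g-\int_{S^*_gM}\sigma(B)\,\ud\mu_g\Big|\leq C\,(\ln\lambda)\,m(1/\lambda)^{-c}.
\]
In the three cases of Corollary \ref{cor:rates} this is $O(\lambda^{-c/(3s)})$, $O(\ue^{-\frac c2\sqrt{\ln\lambda}})$ and $O(\lambda^{-\varepsilon(1/\lambda)})$ respectively.
\end{thm}

\begin{proof}
Put $\nu=1-V$, $\hbar=1/\lambda$ and $\psi=\nu^{(d-2)/4}u$. By \eqref{eq:conf}, $\|(\cH-1)\psi\|=O(\hbar^2)$, and $\|\psi\|$ is bounded above and below. So Theorem \ref{thm:off} applies to $\psi/\|\psi\|$ with $E=E'=1$.

We may assume that $\sigma(B)$ has mean zero. Let $a$ be a compactly supported symbol that equals $\nu\,\sigma(B)$ near $\Sigma_1=S^*_gM$. As in \eqref{eq:transfer}, $a$ has mean zero on $\Sigma_1$ and $\la u,Bu\ra_g=\la\psi,\Op[a]\psi\ra_{g_0}+O(\hbar)$. The symbol $a$ is of class $C^k$. This is enough, because the bound in the proof of Theorem \ref{thm:off} depends only on $|a|_{k_2}$ and extends to such symbols by approximation.
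\end{proof}

\begin{cor}
Every smooth metric with Anosov geodesic flow on a closed connected manifold, in particular every metric of negative curvature, is a $C^\infty$ limit of conformal metrics for which quantum unique ergodicity holds for all eigenfunctions, with a rate faster than every power of $1/\ln\lambda$.
\end{cor}

\begin{proof}
Take this metric as $g_0$, and let $V_0=0$ and $\delta_j=\exp(-(\ln j)^2)$. The Anosov property is open, and the centred Gaussian field $V$ lies in any given $C^\infty$ neighbourhood of $0$ with positive probability. Now apply Theorem \ref{thm:lap}.
\end{proof}

\end{document}
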